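\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\e{\mathbf e}\def\eps{\varepsilon}
\def\cV{\mathcal V}\def\cX{\mathcal X}\def\cD{\mathcal D}\def\cE{\mathcal E}
\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\tr}{tr}

\title[Quadratic forms at the square-root scale]{Inhomogeneous quadratic forms
at the square-root scale and eigenvalue spacing on flat tori of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove the quantitative Oppenheim asymptotic in intervals that shrink down to
the square-root scale, for inhomogeneous forms whose homogeneous part has
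algebraic coefficients in general position. In every dimension $d\ge3$ we obtain
the Berry--Tabor conjecture for pair correlation on an explicit dense set of flat
tori, with arbitrary Aharonov--Bohm flux.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $Q(v)=\frac12\,{}^tvAv$ is a nondegenerate real quadratic form in
$d\ge2$ variables, with $A$ symmetric. We study its values on an affine lattice
$\Z^d+\xi$. Fix a positive continuous function $r_0$ on the unit sphere, put
$\Omega=\{rv:\|v\|=1,\ 0\le r<r_0(v)\}$, and write
\[
N_{Q,\xi,\Omega}(a,b,T)=\#\{v\in(\Z^d+\xi)\cap T\Omega:\ a<Q(v)<b\}.
\]
For indefinite $Q$ and $d\ge3$ the corresponding volume is asymptotic to
$\lambda_{Q,\Omega}(b-a)T^{d-2}$. The following theorem is due to Eskin, Margulis
and Mozes \cite{EMM1} for $\xi=0$, and to Margulis and Mohammadi in general.

\begin{thm}[{\cite[Theorem 1.5]{MM}}]
Let $Q$ have signature $(p,q)$ with $p\ge3$, $q\ge1$. Unless $Q(\cdot+\xi)$ is a
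multiple of a rational polynomial, every fixed interval $(a,b)$ satisfies
\begin{equation}\label{opp}
N_{Q,\xi,\Omega}(a,b,T)\sim\lambda_{Q,\Omega}(b-a)T^{d-2}\qquad(T\to\infty).
\end{equation}
\end{thm}

Signatures $(2,2)$ and $(2,1)$ require Diophantine conditions; see
\cite{EMM2,MM,K}. The spectral questions behind these papers lead, in dimension
three and higher, to intervals that shrink. The critical length is
$b-a=T^{2-d/2}$, where the main term is about the square root of the number of
lattice points in $T\Omega$. We call this the \emph{square-root scale}. Buterus,
G\"otze, Hille and Margulis \cite{BGHM} treat Diophantine forms in intervals that
shrink like a power of $T$, but do not reach this scale. Kim, Marklof and Welsh
\cite{KMW} reach it for certain diagonal forms of signature $(3,3)$. Shorter
intervals are accessible for almost every form \cite{KY}, by methods which give
no examples. We work with the following class.

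\begin{definition}\label{gen}
Put $D(d)=(20d^3+1)^{d^2}$. The form $Q$ is \emph{generic algebraic} if $A$ is
proportional to a matrix with algebraic entries, and no nonzero homogeneous
polynomial over $\Q$ of degree at most $D(d)$ vanishes at $(A_{ij})_{i\le j}$.
\end{definition}

An example is $A_{ij}=r_{ij}2^{1/p_{ij}}$ for $i\le j$, with any nonzero rationals
$r_{ij}$ and distinct primes $p_{ij}>D(d)$. So these forms are dense in the space
of all forms.

\begin{thm}\label{T1}
Let $d\ge5$ and let $Q$ be indefinite and generic algebraic. Let $a<b$ be bounded
functions of $T$ with $(b-a)T^{d/2-2}\to\infty$. Then \eqref{opp} holds,
uniformly in $\xi\in\R^d$.
\end{thm}

For definite forms we have the following.

\begin{thm}\label{T2}
Let $d\ge4$ and let $Q$ be positive definite and generic algebraic. For every
$\eps>0$, uniformly in $\xi$ and $X\ge1$,
\[
\#\{v\in\Z^d+\xi:Q(v)\le X\}=\vol\{Q\le X\}+O(X^{d/4+\eps}).
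\]
\end{thm}

Jarn\'ik \cite{J} obtained this exponent for almost all diagonal forms. For
general irrational forms and $d\ge5$, G\"otze \cite{G} proved the bound
$o(X^{d/2-1})$.

\medskip
\emph{Eigenvalue spacing on flat tori.} Let $\mathfrak h\subset\R^d$ be a lattice.
On $\R^d/\mathfrak h$ the Laplacian with Aharonov--Bohm flux $\phi\in\R^d$ has the
eigenvalues $4\pi^2\|w+\phi\|^2$, where $w$ runs through the dual lattice
$\mathfrak h^*$. In a basis of $\mathfrak h^*$ these are the values of a positive
definite form $Q$ on some $\Z^d+\xi$. If $2\xi\in\Z^d$ we count $v$ and $-v$ only
once and put $\nu=2$. Otherwise we put $\nu=1$. List the resulting eigenvalues as
$\lambda_1\le\lambda_2\le\cdots$ and normalize the mean spacing by setting
$\tilde\lambda_j=\nu^{-1}\vol\{Q\le\lambda_j\}$. The conjecture of Berry and Tabor
\cite{BT} predicts Poisson statistics for a generic torus, and in particular
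\begin{equation}\label{pc}
\lim_{X\to\infty}\frac1X\#\{(i,j):\ i\ne j,\ \tilde\lambda_i\le X,\
a<\tilde\lambda_i-\tilde\lambda_j<b\}=b-a .
\end{equation}

Without flux, \eqref{pc} is known for almost every torus when $d=2$, by Sarnak
\cite{S}, and when $d\ge4$, by VanderKam \cite{V1,V2}. Explicit conditions for
$d=2$ were given in \cite{EMM2}, and with flux in \cite{M1} and
\cite[Corollary 1.11]{MM}. For $d\ge3$, Marklof \cite{M2} treated the cubic torus
with Diophantine flux, and Kim, Marklof and Welsh \cite{KMW} treated
three-dimensional boxes with Diophantine side ratios. Both use that $Q$ is
diagonal. To our knowledge there was no explicit example without flux in any
dimension $d\ge4$. Our main result is the following.

\begin{thm}\label{T3}
Let $d\ge3$ and let $Q$ be positive definite and generic algebraic. Then
\eqref{pc} holds for every $\xi\in\R^d$ and every interval $(a,b)$.
\end{thm}

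Rectangular tori do not satisfy Definition~\ref{gen}, so this theorem does not
contain the results of \cite{M2,KMW}. Our constants are ineffective, and we have
not tried to make $D(d)$ small.

\medskip
\emph{Outline of the proof.} As in \cite{M1,G,BGHM,KMW}, Fourier inversion leads
to a theta sum, whose square is bounded by a height function $\alpha$ along a
horocycle in the space of symplectic lattices. We need a moment of $\alpha$ of
order greater than $1$. The relevant group $\SL_2(\R)$ acts on $\bigwedge^d\R^{2d}$
with highest weight $d$, so the method of \cite{EMM1} stops at order $2/d$.

We pass to a $k$-th tensor power. Its largest highest weight is $dk$, but a Casimir
computation shows that the \emph{average} highest weight is less than $2k$ once $k$
is large, whatever the value of $d$. Rescaling the isotypic components replaces the
largest weight by the average. One must then check that the rescaled lattice has no
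sublattice which is small along the whole horocycle. The Subspace Theorem does
this, once the extreme weights have been discarded.

Several ingredients have precedents. A dilated lattice in an exterior power is used
in \cite[Section 10]{EMM2}, and other modified height functions appear in
\cite{K,KMW}. The function in Section~\ref{s:nondiv} is that of Benoist and Quint
\cite{BQ}; we keep track of its exponents. Averaging weights over forms of high
degree is a standard way of applying the Subspace Theorem \cite{FW,EF}, and that
theorem is combined with nondivergence in \cite{BS}.

\section{Passage to the space of symplectic lattices}

Let $G=\Sp(2d,\R)$ act on pairs $(x,y)\in\R^d\times\R^d$. For a symmetric matrix
$S$, invertible in the case of $F_S$, put
\[
E_S(x,y)=(0,Sx),\qquad F_S(x,y)=(S^{-1}y,0),\qquad Z(x,y)=(-x,y).
\]
Then $(E_S,Z,F_S)$ is an $\mathfrak{sl}_2$-triple. Let $H\cong\SL_2(\R)$ be the
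subgroup given by $S=A$, and write
\[
n(S)=\exp E_S,\qquad u_t=n(tA),\qquad \bar u_t=\exp(tF_A),\qquad a_T=T^Z .
\]
Thus $a_Tu_ta_T^{-1}=u_{T^2t}$. A \emph{Lagrangian vector} is a nonzero
decomposable $w\in\bigwedge^d\Z^{2d}$ representing a Lagrangian subspace. Let
$\alpha(g)$ be the maximum of $\|gw\|^{-1}$ over Lagrangian vectors. By Siegel's
reduction theory, $g$ is the product of a bounded element of $G$, a diagonal matrix
with entries $c_1,\dots,c_d,c_1^{-1},\dots,c_d^{-1}$ where $0<c_i\ll1$, and an
element of $\Sp(2d,\Z)$. Hence $\alpha\gg1$, and every Schwartz function $\Phi$
satisfies
\begin{equation}\label{lip}
s^{2d}\sum_{z\in\Z^{2d}}|\Phi(sgz)|\ll\alpha(g)\qquad(0<s\le1).
\end{equation}
Also $\alpha(a_Tu_t)$ is even in $t$ and is $O(T^d)$ for $T\ge1$.

Let $\e(x)=e^{2\pi ix}$. For real $f\in C_c^\infty(\R^d)$ define
\[
\theta(t)=\sum_{v\in\Z^d+\xi}f(v/T)\,\e(tQ(v)),\qquad
\Phi(x,y)=\int f(z+\tfrac x2)f(z-\tfrac x2)\,\e(y\cdot z)\,dz .
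\]
In $|\theta|^2$ write the two summation variables as $z\pm x/2$ and apply Poisson
summation in $z\in\Z^d+\xi+x/2$. This gives
\begin{equation}\label{theta}
T^{-d}|\theta(t)|^2=\sum_{x,y\in\Z^d}(-1)^{x\cdot y}\,\e(-y\cdot\xi)\,
\Phi\bigl(a_Tu_t(x,y)\bigr)\ll\alpha(a_Tu_t).
\end{equation}
All our results rest on the next estimate, which is proved in
Sections~\ref{s:nondiv}--\ref{s:proof}.

\begin{thm}\label{moment}
Let $Q$ be generic algebraic. There is $p>1$ such that for all $C\ge1$, $\eps>0$
and $T\ge1$,
\[
\frac1L\int_L^{2L}\alpha(a_Tu_t)^p\,dt\ \ll_{Q,C,\eps}\
\begin{cases}1&\text{if } 1\le L\le T^C,\\
T^\eps&\text{if } (CT)^{-1}\le L\le1.\end{cases}
\]
\end{thm}

\section{The counting theorems}

In this section we deduce the results of the introduction from
Theorem~\ref{moment} and Appendix~\ref{s:equi}. Put $I(s)=\int f(z)\e(sQ(z))\,dz$,
so that $I(s)\ll(1+|s|)^{-d/2}$. Poisson summation and integration by parts give
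$c>0$ such that, for every $J$,
\begin{equation}\label{major}
\theta(t)=T^dI(T^2t)+O_J(T^{-J})\qquad(|t|\le c/T).
\end{equation}
For $|t|>c/T$ we have $T^dI(T^2t)\ll T^{d/2}$. So for a Schwartz function
$\varphi(x)=\int\hat\varphi(t)\e(tx)\,dt$, uniformly in $\xi$ and $\varphi$,
\begin{multline}\label{smooth}
\sum_{v\in\Z^d+\xi}f(v/T)\varphi(Q(v))-\int f(v/T)\varphi(Q(v))\,dv\\
\ll T^{d/2}\int_{|t|>c/T}|\hat\varphi(t)|\,\alpha(a_Tu_t)^{1/2}\,dt
+T^{-2}\|\hat\varphi\|_\infty .
\end{multline}
In each application below, the range $|t|>T^{d+1}$ is negligible by rapid decay
and $\alpha\ll T^d$. The remaining range is cut into dyadic intervals.

\begin{proof}[Proof of Theorem~\ref{T1}]
Take $\varphi(x)=\psi((x-a)/(b-a))$ with $\psi\in C_c^\infty(\R)$. By
Theorem~\ref{moment}, the right side of \eqref{smooth} is
$O(T^{d/2}(1+(b-a)T^\eps))=o((b-a)T^{d-2})$. Since $I$ is integrable, the image of
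$f(v)\,dv$ under $Q$ has a continuous density $J_f$. The integral in
\eqref{smooth} is therefore $(b-a)T^{d-2}(J_f(0)\int\psi+o(1))$. The functional
$f\mapsto J_f(0)$ is a homogeneous measure on the cone $Q=0$. It gives mass zero to
$\partial\Omega$ and mass $\lambda_{Q,\Omega}$ to $\Omega$. Now approximate the
indicator functions of $\Omega$ and $(0,1)$ from above and below.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Take $T=X^{1/2}$ large and $f=1$ on $\{Q\le2\}$. Let $\varphi_\pm$ be the indicator
function of $[-X,X\pm T^{-d}]$, convolved with a fixed smooth probability density
rescaled to $[-T^{-d},T^{-d}]$. The count lies between the two sums in
\eqref{smooth}, and both integrals equal $\vol\{Q\le X\}+O(1)$. We have
$\hat\varphi_\pm(t)\ll_J\min(X,|t|^{-1})(1+|t|T^{-d})^{-J}$, so
Theorem~\ref{moment} bounds the error by $O(T^{d/2+\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
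Let $L=T^{d-2}$ and $\rho(x)=\frac{d}{dx}\vol\{Q\le x\}$. Take $f=h\circ Q$ with
real $h\in C_c^\infty(0,\infty)$, and $\psi\in C_c^\infty(\R)$. Then
\[
\frac1{T^d}\sum_{v,v'\in\Z^d+\xi}f(\tfrac vT)f(\tfrac{v'}T)\,
\psi\bigl(L(Q(v)-Q(v'))\bigr)
=\frac1L\int\hat\psi(t/L)\,\frac{|\theta(t)|^2}{T^d}\,dt .
\]
By \eqref{major}, the range $|t|\le c/T$ contributes in the limit
$\hat\psi(0)\int|I|^2=\int\psi\cdot\int h^2\rho^2$. The range $c/T<|t|\le1$
contributes $O(T^\eps/L)=o(1)$.

For $|t|>1$ we use Appendix~\ref{s:equi}. There the sum in \eqref{theta} is written
as $\Theta(a_Tu_tx_0)$, with $\Theta$ continuous on a homogeneous space $\cX$.
Multiply $\Theta$ by a continuous compactly supported cutoff equal to $1$ on
$\{\alpha\le K\}$. By Theorem~\ref{moment} this changes the integral by
$O(K^{1-p})+o(1)$. Apply Proposition~\ref{equi} on each interval $[j,j+1]$, and then
let $K\to\infty$. By Lemma~\ref{mean}, the contribution of $|t|>1$ tends to
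$\psi(0)\int_\cX\Theta=\nu\psi(0)\int f^2$. This is exactly the limiting
contribution of the pairs with $v'=\pm v$.

Consequently, if we give mass $T^{-d}$ to each of the points
\[
(x,s)=\bigl(Q(v)/T^2,\ L(Q(v)-Q(v'))\bigr),\qquad v'\ne\pm v,
\]
the resulting measures converge vaguely on $(0,\infty)\times\R$ to
$\rho(x)^2\,dx\,ds$. Each pair of indices $(i,j)$ comes from $\nu^2$ pairs $(v,v')$,
and $\tilde\lambda_i-\tilde\lambda_j=\rho(x)s/\nu+o(1)$ on compact sets. So the
number of pairs in \eqref{pc} with $X/2<\tilde\lambda_i\le X$ is asymptotic to
$(b-a)X/2$. Summing over dyadic ranges gives \eqref{pc}.
\end{proof}

\section{Lattices in a representation of $\SL_2(\R)$}\label{s:nondiv}

Let $\cV$ be any finite-dimensional real representation of $\SL_2(\R)$, with a
Euclidean norm. We keep the notation $a_Y,u_\zeta$. For $w$ in an exterior power of
$\cV$, let $w^{(\mu)}$ be its isotypic component of highest weight $\mu\ge0$, and put
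\[
\|w\|_Y=\max_\mu Y^\mu\|w^{(\mu)}\| .
\]
For $Y\ge1$, $|\zeta|\le2$, $\mu\ge1$ and $s>0$ we have
\begin{gather}
Y^{-\mu}\|w^{(\mu)}\|\ll\|a_Yu_\zeta w^{(\mu)}\|\ll Y^\mu\|w^{(\mu)}\|,\label{F1}\\
\bigl|\{\zeta\in[-1,1]:\|a_Yu_\zeta w^{(\mu)}\|<(sY)^\mu\|w^{(\mu)}\|\}\bigr|\ll s.
\label{F2}
\end{gather}
The second bound holds because the weight $\mu$ part of $u_\zeta w^{(\mu)}$ is a
polynomial of degree at most $\mu$ whose largest coefficient is
$\asymp\|w^{(\mu)}\|$.

\begin{prop}\label{nondiv}
For every $\eps>0$ there is $c>0$ with the following property. Let
$\Delta\subset\cV$ be a lattice and let $Y_0\ge1$. Suppose that $\|w\|_{Y_0}\ge1$ for
all nonzero decomposable $w\in\bigwedge^r\Delta$, $1\le r\le\dim\cV$. Then for all
$Y,S\ge1$,
\[
\bigl|\{\zeta\in[1,2]:\ \|v\|_S\le c\text{ for some nonzero }
v\in a_Yu_\zeta\Delta\}\bigr|\ \ll_{\cV,\eps}\ S^{-2+\eps}+Y^\eps\frac{Y_0}{YS}.
\]
\end{prop}

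\begin{proof}
We may assume $\eps<1/2$ and $Y_0\le YS$. We will choose $K$ large and then
$\varrho$ small, and we put $c_r=\varrho^{\,r(2\dim\cV-r)}$. For
$w\in\bigwedge^r\cV$ let $\varphi(w)=\sup\{Y>0:\|w\|_Y\le c_r\}$. This is $0$ if
$\|w^{(0)}\|>c_r$, and otherwise
\[
\varphi(w)=\min_{\mu\ge1}\bigl(c_r/\|w^{(\mu)}\|\bigr)^{1/\mu}.
\]
Let $\varphi(\Delta)$ be the supremum over the vectors $w$ representing nonzero
primitive sublattices. By hypothesis $\varphi(\Delta)\le Y_0$.

By \eqref{F1}, for $|\zeta|\le1$ the element $a_Ku_\zeta$ multiplies $\varphi(w)$ by a
factor between $(C_0K)^{-1}$ and $C_0K$. By \eqref{F2}, applied to the minimizing
$\mu$, this factor exceeds $y$ on a set of measure $O(1/(Ky))$. Hence for
$1<\beta<2$,
\begin{equation}\label{contr}
\int_{-1}^1\varphi(a_Ku_\zeta w)^\beta\,d\zeta\ll_\beta K^{\beta-2}\varphi(w)^\beta .
\end{equation}
The constants so far do not depend on $K$ or $\varrho$.

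Put $K'=(C_0K)^2$. Let $\Delta'$ be a lattice with $K'<\varphi(\Delta')<\infty$, and
put $Y_1=\varphi(\Delta')/K'$. We claim that the primitive sublattices with
$\varphi\ge Y_1$ form a chain. Suppose two of them, of ranks $r,r'$, are not nested.
Let $w_\cap,w_+$ represent their intersection and the primitive closure of their
sum, of ranks $r_\cap,r_+$. By \eqref{F2} there is a $\zeta$ with
$\|a_{Y_1}u_\zeta w\|\gg\|w\|_{Y_1}$ for both $w=w_\cap$ and $w=w_+$. The product of
the covolumes of two sublattices is at least that of their intersection and their
sum. Applying this in $a_{Y_1}u_\zeta\Delta'$ gives
\[
\|w_\cap\|_{Y_1}\|w_+\|_{Y_1}\ll c_rc_{r'}\le\varrho^2c_{r_\cap}c_{r_+}.
\]
So one of these two vectors, say $w$ of rank $r''$, has
$\|w\|_{Y_1}\ll\varrho c_{r''}$. If $\varrho$ is small in terms of $K$, then $r''>0$
and $\varphi(w)\ge2K'Y_1=2\varphi(\Delta')$. This contradiction proves the claim.

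Only the at most $\dim\cV$ members of the chain matter in computing
$\varphi(a_Ku_\zeta\Delta')$. So by \eqref{contr}, for $K$ large and
$\beta\in\{1+\eps,2-\eps\}$,
\begin{equation}\label{drift}
\frac12\int_{-1}^1\varphi(a_Ku_\zeta\Delta')^\beta\,d\zeta
\le K^{\beta-2+\eps/2}\varphi(\Delta')^\beta\qquad\text{if }\varphi(\Delta')>K'.
\end{equation}

Put $\Delta_0=u_{3/2}\Delta$ and $\Delta_j=a_Ku_{\zeta_j}\Delta_{j-1}$, with
$\zeta_j$ independent and uniform on $[-1,1]$. Choose $J\ge1$ with $K^J\asymp Y$.
Then $\Delta_J=a_{K^J}u_\zeta\Delta$, where $\zeta=\frac32+\zeta_1+K^{-2}\zeta_2+\cdots$
has density $\frac12$ on $[1,2]$. With $c=c_1$, the event in the proposition implies
$\varphi(\Delta_J)\gg S$. We bound the probability of this by iterating
\eqref{drift} and using Markov's inequality.

Take $\beta=1+\eps$ for the paths with $\varphi(\Delta_j)>K'$ for all $j<J$. They
contribute $\ll Y^{-1+2\eps}(Y_0/S)^{1+\eps}\le Y^{3\eps}Y_0/(YS)$. Take
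$\beta=2-\eps$ for the paths on which $j$ is the last index below $J$ with
$\varphi(\Delta_j)\le K'$. They have $\varphi(\Delta_{j+1})\ll1$ and contribute
$\ll K^{-\eps(J-j)/2}S^{-2+\eps}$. Sum over $j$ and replace $\eps$ by $\eps/3$.
\end{proof}

\section{Tensor powers of Lagrangian vectors}\label{s:tensor}

In this section $Q$ is generic algebraic, scaled so that $A$ has algebraic entries.
Put
\[
k=20d^2,\qquad\kappa^2=\frac{dk(k+d+1)}{d+1}.
\]
Then $k/\kappa\le\sqrt{3/2}$ and $\kappa\le k\sqrt{d/(d+1)}+d<k-3d$. We fix $p_1$ with
\begin{equation}\label{p1}
1<p_1<k/(\kappa+3d).
\end{equation}

Let $V$ be the span of the tensors $w^{\otimes k}$, where $w$ is a Lagrangian vector.
This is the absolutely irreducible representation of $G$ with highest weight
$(k,\dots,k)$. It is spanned by the coefficients of a polynomial map
$S\mapsto(n(S)w_0)^{\otimes k}$ of degree $dk$. Hence
$\dim V\le(dk+1)^{d(d+1)/2}$ and $dk\dim V\le D(d)$. Let $V(\Z)$ be the lattice of
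integral tensors in $V$.

We use two decompositions of $V$. The eigenspaces $V_n$ of $Z$ are rational, and
$V(\Z)$ is the sum of the lattices $V_n(\Z)$. The $H$-isotypic components $V^m$, of
highest weight $m$, are defined over $\Q(A)$. The integers $n$ and $m$ are even and
at most $dk$ in absolute value.

\begin{lem}\label{casimir}
Let $W\subset V_n$ be a rational subspace. Put $V^{\ge m}=\bigoplus_{m'\ge m}V^{m'}$
and $g_m=\dim(W\cap V^{\ge m})-\dim(W\cap V^{\ge m+2})$. Then
\[
\sum_m g_m\bigl(m(m+2)-n^2\bigr)\le2\kappa^2\dim W .
\]
\end{lem}

\begin{proof}
We complexify, and define $V_S^{\ge m}$ in the same way for every invertible complex
symmetric $S$. For $m\ge|n|$ we have $V_n\cap V_S^{\ge m}=E_S^{(m+n)/2}V_{-m}$, and
this power of $E_S$ is injective on $V_{-m}$. So $\dim(W\cap V_S^{\ge m})$ is
determined by the rank of a matrix whose minors are homogeneous rational
polynomials in $S$ of degree at most $dk\dim V$. By Definition~\ref{gen}, this
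dimension is minimal at $S=A$. By partial summation it suffices to prove the
inequality for one $S$.

Give $V\otimes\C$ the standard Hermitian norm and take $S=U\,{}^tU$ with $U$ unitary.
Then $F_S=E_S^*$, the spaces $V_S^m$ are orthogonal, and the operator
$\mathcal T_S=2(E_SE_S^*+E_S^*E_S)$ acts on $V_n\cap V_S^m$ by $m(m+2)-n^2$.
Orthogonal projections satisfy $\dim(W\cap W')\le\tr(P_WP_{W'})$. By partial
summation again, the sum in the lemma is at most $\tr(P_W\mathcal T_S)$.

The unitary group acts irreducibly on complex symmetric matrices, a space of
dimension $d(d+1)/2$, and $\tr SS^*=d$. If $(S_j)$ is an orthonormal basis of this
space, Schur orthogonality gives
\[
\int\mathcal T_{U\,{}^tU}\,dU=\frac4{d+1}\sum_j
\bigl(E_{S_j}E_{S_j}^*+E_{S_j}^*E_{S_j}\bigr).
\]
Complete the $E_{S_j}$ and $E_{S_j}^*$ to a basis $(X_i)$ of $\mathfrak{sp}(2d,\C)$,
orthonormal for $\tr XX^*$. The last sum is at most the Casimir operator
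$\sum X_iX_i^*$, which acts on $V$ by
$\frac12\sum_{i=1}^dk(k+2i)=\frac12dk(k+d+1)$. So the average of $\mathcal T_S$ is at
most $2\kappa^2$, and some $S$ has the required property.
\end{proof}

Take $W=V_n$ and sum over $n$. Since $n^2$ has average $m(m+2)/3$ on $V^m$, the
Cauchy--Schwarz inequality gives
\begin{equation}\label{avg}
\sum_m m\dim V^m\le\sqrt3\,\kappa\dim V .
\end{equation}

We next introduce coordinates. Let $P_m=V^m\cap V_{-m}$, and fix a basis of it
defined over $\Q(A)$. Write $v=\sum_m\sum_{r=0}^mE_A^rv_{m,r}/r!$ with
$v_{m,r}\in P_m$. Define a linear map $v_m$ from polynomials of degree at most $m$ to
$P_m$ by $v_m[z^r]=v_{m,r}$. Then
\begin{equation}\label{coord}
(a_Tu_tv)_{m,j}=T^{2j-m}\,v_m[(z+t)^j].
\end{equation}

Let $T\ge1$, and let $L$ be an integral power of $2$ with $TL\ge1$. Put $M=T^2L$, let
$1<B\le M$, and put $R=M/B$. Define $s_\pm\ge0$ and $n_\pm$ by
\[
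T=B^{s_+},\qquad TL=B^{s_-},\qquad n_\pm=2\lceil\kappa s_\pm\rceil .
\]
Then $R=B^{s_-+s_+-1}$. We keep only a window of weights, and put
\[
V'=\bigoplus_{-n_-\le n\le n_+}V_n,\qquad \Lambda=a_{L^{-1/2}}V'(\Z).
\]
There are finitely many possibilities for $V'$. The coordinates on $V'$ are the
$v_{m,r_m+i}$ with $0\le i\le l_m$, where
\[
r_m=\tfrac12\bigl(m-\min(m,n_-)\bigr),\qquad
l_m=\tfrac12\bigl(\min(m,n_-)+\min(m,n_+)\bigr).
\]
For $x\in V'$ and $0\le j\le l_m$ put
\[
\ell^\zeta_{m,j}(x)=x_m[z^{r_m}(z+\zeta)^j]\in P_m .
\]

\begin{lem}\label{short}
Let $\delta$ be smaller than a constant depending on $A$. If $\zeta\in[1,2]$ and
$\alpha(a_Tu_{L\zeta})>1/\delta$, then some nonzero $x\in\Lambda$ satisfies
$\|\ell^\zeta_{m,j}(x)\|\ll\delta^kM^{m/2-j}$ for all $m,j$.
\end{lem}

\begin{proof}
Put $t=L\zeta$ and take a Lagrangian vector with $\|a_Tu_tw\|<\delta$. Let
$v=a_{L^{-1/2}}w^{\otimes k}$, and let $x$ be its projection to $V'$. We have
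$a_{M^{1/2}}u_\zeta v=a_Tu_tw^{\otimes k}$, so \eqref{coord} gives
$\|v_m[(z+\zeta)^j]\|\ll\delta^kM^{m/2-j}$. Expanding $z^{r_m}$ in powers of
$z+\zeta$ gives the bound for $x$.

It remains to show that $x\ne0$. Let $n'$ and $n''$ be the lowest and highest weights
occurring in $w$. Weight components of $w$ are integral, so
$\|a_Tu_tw\|\ge T^{n'}$, and $n'<0$. A computation in $\SL_2$ gives
$a_Tu_t=g\,a_{1/(Tt)}\bar u_{1/t}$ with
$g=\left(\begin{smallmatrix}1/(T^2t)&-1\\1&0\end{smallmatrix}\right)$ bounded. Hence
$\|a_Tu_tw\|\gg(Tt)^{-n''}$, and $n''>0$. In suitable dual bases $(e_i),(f_i)$ of the
two copies of $\R^d$, the vector $w$ is a wedge product of vectors
$c_ie_i+c_i'f_i$. So all the weights $n',n'+2,\dots,n''$ occur in $w$, including
either $0$ or both of $\pm1$. As $k$ is even, $w^{\otimes k}$ has a nonzero
component in $V_0\subset V'$.
\end{proof}

Fix an algebraic $\zeta_0\in[1,2]$ of degree greater than $D(d)$ over $\Q(A)$. A
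\emph{real form of type $(m,j)$} is a coordinate of $\ell^{\zeta_0}_{m,j}$; its
\emph{size} is $M^{m/2}R^{-j}$. A \emph{rational form of type $n$} is a coordinate
for a fixed basis of $V_n(\Z)$; its \emph{size} is $L^{n/2}$. On $\Lambda$, a rational
form takes values in $\Z[1/2]$ whose $2$-adic absolute value is at most its size.

\begin{lem}\label{forms}
Let $W\subset V'$ be a rational subspace. There are $\dim W$ real forms independent
on $W$, and $\dim W$ rational forms independent on $W$, such that the product of all
their sizes is at most $B^{(\kappa+3d)\dim W}$.
\end{lem}

\begin{proof}
We degenerate $W$ twice. First let $W^0=\lim_{s\to\infty}a_sW$. This is a sum of
rational subspaces $W_n^0\subset V_n$. For each $n$ choose $\dim W_n^0$ rational forms
of type $n$ independent on $W_n^0$. Together they are independent on $W$.

Real forms which are independent on $W^0$ are also independent on $W$. Indeed,
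$\ell^\zeta_{m,j}$ is a multiple of $\ell^1_{m,j}\circ a_{\zeta^{-1/2}}$. So
independence on $W^0$ does not depend on $\zeta>0$, and it implies independence on
$W$ for small $\zeta$. The determinant on $W$ is thus a nonzero polynomial in $\zeta$
over $\Q(A)$ of degree at most $D(d)$, and it does not vanish at $\zeta_0$.

Next multiply each $V^m$ by $s^m$ and let $s\to0$. Then $W^0$ tends to a sum of
subspaces $W_{m,i}\subset V^m\cap V_n$, where $n=2(r_m+i)-m$. Their dimensions are
the numbers $g_m$ of Lemma~\ref{casimir} for $W_n^0$. Each real form is only rescaled
in this process. So it is enough to find, for each $m$, real forms independent on
$\bigoplus_iW_{m,i}$.

Let $\sigma$ be any permutation of $\{0,\dots,l_m\}$. For each $j$ take a nonzero
polynomial $q_j$ divisible by $(z+\zeta_0)^j$ which involves only the $j+1$ monomials
$z^i$ with $\sigma(i)\le j$. A polynomial with a nonzero root of multiplicity $j$
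has more than $j$ terms, so all these monomials occur. Regard $W_{m,i}$ as a subspace
of $P_m$, and choose $\dim W_{m,i}$ coordinates independent on it. The corresponding
coordinates of $x_m[z^{r_m}q_{\sigma(i)}]$, taken for all $i$, form an invertible
block triangular system on $\bigoplus_iW_{m,i}$. Now expand each $q_j$ in the powers
$(z+\zeta_0)^{j'}$, $j'\ge j$, and use multilinearity of the determinant. As $R\ge1$,
we get independent real forms whose sizes have product at most
$\prod_i(M^{m/2}R^{-\sigma(i)})^{\dim W_{m,i}}$.

Including the rational forms, each dimension of $W_{m,i}$ therefore contributes the
factor $B^{\gamma}$, where
\[
\gamma=s_-\frac{m+n}2+s_+\frac{m-n}2-(s_-+s_+-1)\sigma(i).
\]
For each $m$ we use the best of three permutations: $\sigma(i)=i$;
$\sigma(i)=l_m-i$; and an ordering by distance from $l_m/2$, for which
$\sigma(i)\ge|2i-l_m|-1$. The best one does at least as well as any convex
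combination of the three.

Replacing $s_\pm$ by $n_\pm/(2\kappa)$ changes $\gamma$ by at most $2dk/\kappa$. Apply
Lemma~\ref{elem} with these new values and with $m/\kappa$, $n/\kappa$, $i/\kappa$.
The term $-1$ in the third permutation costs at most $dk/(4\kappa)$. Since
$\frac94dk/\kappa\le3d$, we obtain a convex combination for which
\[
\gamma\le\frac\kappa2+\frac{m^2-n^2}{4\kappa}+3d\qquad\text{for all }i.
\]
Multiply by $\dim W_{m,i}$, sum, and apply Lemma~\ref{casimir} to each $W_n^0$.
\end{proof}

We need the Subspace Theorem in Schlickewei's form \cite{Sch}. Let $r\ge2$ and
$\eps>0$. Let $\ell_1,\dots,\ell_r$ be independent linear forms in $r$ variables with
real algebraic coefficients, and $\ell'_1,\dots,\ell'_r$ independent forms with
rational coefficients. Then the vectors $x\in\Z^r$ with
$\prod_i|\ell_i(x)|\,|\ell_i'(x)|_2\le\|x\|^{-\eps}$ lie in finitely many proper
rational subspaces.

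\begin{prop}\label{initial}
Let $\eta,C>0$. Suppose that $M^{-1/p_1}\le\delta\le M^{-\eta}$ and $B=\delta^{-p_1}$.
If $M$ is large in terms of $A,\eta,C$, then no nonzero $x\in\Lambda$ satisfies
\[
\|\ell^{\zeta_0}_{m,j}(x)\|\le C\delta^kM^{m/2}R^{-j}\qquad\text{for all }m,j.
\]
\end{prop}

\begin{proof}
Fix one of the possible spaces $V'$. We show by induction on $\dim W$ that a rational
subspace $W\subset V'$ contains no solution once $M\ge M_0(W)$. For a solution
$x\in W$, the forms of Lemma~\ref{forms} satisfy
\[
\prod_i|\ell_i(x)|\,|\ell_i'(x)|_2\ll(\delta^kB^{\kappa+3d})^{\dim W}\le M^{-\eta'},
\]
where $\eta'=\eta(k-p_1(\kappa+3d))>0$ by \eqref{p1}. Multiplying $x$ by a power of
$2$ does not change the product. Since $M^{-1}\le L\le M$, we may thus make $x$
integral with $\|x\|\le M^{O(1)}$. There are finitely many choices for the forms. If
$\dim W=1$, the product is bounded below, so $M$ is bounded. If $\dim W\ge2$, the
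Subspace Theorem puts all solutions with large $M$ into finitely many proper rational
subspaces of $W$, and the inductive hypothesis applies.
\end{proof}

\section{Proof of Theorem~\ref{moment}}\label{s:proof}

Scaling $A$ only rescales $t$, and multiplying $T$ by a constant changes $\alpha$ by
a bounded factor. So we may adopt the assumptions and notation of
Section~\ref{s:tensor}. In the first case of the theorem we then have
$1\ll L\ll T^C$. We may also assume that $M$ is large, since otherwise $T$ is
bounded. Put
\[
\cE(\delta)=\{\zeta\in[1,2]:\alpha(a_Tu_{L\zeta})>1/\delta\}.
\]

\emph{Large heights.} We claim that for all small $\eta,\eps>0$ and large $M$,
\begin{equation}\label{deep}
|\cE(\delta)|\ll M^\eps\delta^{p_1}\qquad(\delta\le M^{-\eta}).
\end{equation}
Take $B=\delta^{-p_1}$. First let $\delta=M^{-1/p_1}$, so that $R=1$. The maps
$\ell^{\zeta_0}_{m,j}$ are bounded combinations of the $\ell^\zeta_{m,j'}$. So
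Lemma~\ref{short} and Proposition~\ref{initial} show that $\cE(\delta)$ is empty. We
may therefore assume $\delta\ge M^{-1/p_1}$.

The space $V'$ need not be $H$-invariant. We give it a new action of $\SL_2(\R)$, in
which $V'\cap V^m$ has highest weight $l_m$, by
\[
(a'_Yu'_\zeta x)_{m,r_m+j}=Y^{2j-l_m}\,\ell^\zeta_{m,j}(x).
\]
Let $\cD$ multiply $V'\cap V^m$ by $c'\delta^{-k}M^{-m/2}R^{l_m/2}$, where $c'$ is a
small constant. We apply Proposition~\ref{nondiv} with
\[
\Delta=\cD\Lambda,\qquad Y_0=R^{1/2},\qquad Y=M^{1/2},\qquad S=B^{1/2}.
\]
The coordinates of $a'_{Y_0}u'_{\zeta_0}\cD x$ are
$c'\delta^{-k}M^{-m/2}R^j\ell^{\zeta_0}_{m,j}(x)$. By Proposition~\ref{initial}, the
first minimum of $a'_{Y_0}u'_{\zeta_0}\Delta$ tends to infinity with $M$. By
Minkowski's theorem so do the covolumes of all its nonzero sublattices, and
\eqref{F1} verifies the hypothesis of Proposition~\ref{nondiv}.

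Now let $\zeta\in\cE(\delta)$ and let $x$ be given by Lemma~\ref{short}. The component
of $a'_Yu'_\zeta\cD x$ in $V'\cap V^m$ is $O(c'S^{-l_m})$, so
$\|a'_Yu'_\zeta\cD x\|_S\le c$. Since $Y_0/(YS)=S^{-2}=\delta^{p_1}$, we obtain
\eqref{deep}.

\medskip
\emph{Small heights.} Suppose $1\ll L\ll T^C$. We claim that there is $\eta>0$ such
that for every $\eps>0$,
\begin{equation}\label{shallow}
|\cE(\delta)|\ll\delta^{p_1-\eps}\qquad(M^{-\eta}\le\delta\le1).
\end{equation}
We may assume that $\delta$ is small. This time we use all of $V$, with the action of
$H$. Let $S=\delta^{-p_1/2}$, let $\cD$ multiply $V^m$ by $c'\delta^{-k}S^{-m}$, and
put $\Delta=\cD a_{L^{-1/2}}V(\Z)$ and $Y=M^{1/2}$. If $\zeta\in\cE(\delta)$, the
$k$-th power of a short Lagrangian vector gives a nonzero $v\in a_Yu_\zeta\Delta$ with
$\|v\|_S\le c$.

We check the hypothesis of Proposition~\ref{nondiv} with $Y_0=L^{1/2}\delta^{-C_3}$.
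Here and below the $C_i$ depend only on $A$. Let $w\in\bigwedge^rV(\Z)$ be nonzero and
decomposable. If $r=\dim V$ we need $\det\cD\ge1$. This follows from \eqref{avg},
because $\frac{\sqrt3}2p_1\kappa<k$.

Suppose $r<\dim V$. Then $Zw\ne0$ or $E_Aw\ne0$. Otherwise the linear independence of
the entries of $A$ over $\Q$ would give $E_{S'}w=0$ for all symmetric $S'$. Then
$F_{S'}w=0$ for all invertible $S'$, so $w$ would be $G$-invariant, contrary to the
irreducibility of $V$. By Liouville's inequality, some $\mu\ge1$ therefore has
$\|w^{(\mu)}\|\gg\|w\|^{-C_1}$. Since $\cD$ commutes with $H$,
\[
\|\cD a_{L^{-1/2}}w\|_{Y_0}\gg\delta^{C_2}\|w\|_{\delta^{-C_3}}
\gg\delta^{C_2}\max\bigl(\|w\|,\ \delta^{-C_3}\|w\|^{-C_1}\bigr).
\]
For $C_3$ large, the left side is thus at least $1$.

Proposition~\ref{nondiv} now gives
$|\cE(\delta)|\ll\delta^{p_1-\eps}+M^\eps\delta^{-C_3}T^{-1}$. As $M\ll T^{C+2}$, the
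second term is $O(\delta^2)$ when $\eta$ and $\eps$ are small. This proves
\eqref{shallow}.

\medskip
Finally fix $1<p<p_1$ and sum $\delta^{-p}|\cE(\delta)|$ over dyadic $\delta$. By
\eqref{deep} with $\eps<\eta(p_1-p)$, the terms with $\delta\le M^{-\eta}$ contribute
$O(1)$. In the first case of the theorem, the other terms contribute $O(1)$ by
\eqref{shallow}. In the second case they contribute $O(M^{\eta p})$ trivially, where
$M\ll T^2$ and $\eta$ is arbitrarily small. \qed

\appendix
\section{Equidistribution of horocycle averages}\label{s:equi}

Let $q$ be a common denominator of $\xi$ if $\xi\in\Q^d$, and $q=1$ otherwise. Let
$\Gamma\subset\Sp(2d,\Z)$ be the principal congruence subgroup of level $2q$. For
$g\in G$ and a character $\chi$ of $\Z^{2d}$ put
\[
\Theta(g,\chi)=\sum_{x,y\in\Z^d}(-1)^{x\cdot y}\chi(x,y)\,\Phi(g(x,y)).
\]
Then $\Theta(g\gamma,\chi\circ\gamma)=\Theta(g,\chi)$ for $\gamma\in\Gamma$. Put
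$\chi_0(x,y)=\e(-y\cdot\xi)$.

If $\xi\notin\Q^d$, let $\cX$ be the space of pairs $(g,\chi)$ modulo $\Gamma$, which
is $(G\ltimes\R^{2d})/(\Gamma\ltimes\Z^{2d})$. If $\xi\in\Q^d$, allow only
$\chi=\chi_0$, so that $\cX=G/\Gamma$. Give $\cX$ its invariant probability measure.
Let $\cX_0$ consist of the points $(n(S),\chi)\in\cX$ with
$\chi(0,\cdot)=\chi_0(0,\cdot)$. This set is compact and $u_t$-invariant. It contains
$x_0=(1,\chi_0)$, and the sum in \eqref{theta} is $\Theta(a_Tu_tx_0)$.

We use Ratner's theorems \cite{R1,R2}. Under a connected group generated by
unipotent one-parameter subgroups, the orbit closure of a point $x$ is a finite
volume orbit $Fx$ of a closed connected subgroup $F$ containing that group. For given
$x$, only countably many $F$ arise. We also use \cite[Theorem 2]{DM}: if $x_i\to x$,
the $u_t$-orbit of $x$ is dense, and $T_i\to\infty$, then
$T_i^{-1}\int_0^{T_i}\varphi(u_tx_i)\,dt\to\int\varphi$ for all $\varphi\in C_c(\cX)$.

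\begin{prop}\label{equi}
Suppose the $A_{ij}$, $i\le j$, are linearly independent over $\Q$. For
$\varphi\in C_c(\cX)$ we have $\int_0^1\varphi(a_Tu_tx)\,dt\to\int\varphi$ as
$T\to\infty$, uniformly in $x\in\cX_0$.
\end{prop}

\begin{proof}
Let $\omega\in H$ be the Weyl element
$\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. We first show that $Hx$
is dense for each $x\in\cX_0$. By Kronecker's theorem, the closure of the
$u_t$-orbit of $x$ in $G/\Gamma$ is an orbit of the whole group $\{n(S)\}$. This group
and its conjugate by $\omega$ generate $G$. So the $H$-orbit is dense in $G/\Gamma$.

If $\xi\notin\Q^d$, write $\overline{Hx}=Fx$. Then $F$ maps onto $G$, so it is either
$G\ltimes\R^{2d}$ or the stabilizer of a point of $\R^{2d}$. As $H$ fixes only the
origin, the second case gives $F=G$. But $Gx$ is closed only if the character of $x$
has a finite $\Gamma$-orbit, which forces $\xi\in\Q^d$. So $Hx$ is dense.

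The group $\omega\{u_s\}\omega^{-1}$ has distinct conjugates under distinct elements
$u_{-t}$, and any two of these conjugates generate $H$. By countability,
$\omega^{-1}u_tx$ therefore has a dense $u_s$-orbit for all but countably many $t$.

The identity $a_su_t=\bar u_{-1/s}\,u_s\,\omega^{-1}u_{t+1/s}$ and uniform continuity
give
\[
\int_0^1\varphi(a_Tu_tx)\,dt=\int_0^1\frac1{\eps T}\int_T^{(1+\eps)T}
\varphi(u_s\omega^{-1}u_tx)\,ds\,dt+o(1),
\]
uniformly in $x$, as $T\to\infty$ and then $\eps\to0$. Let $x_i\to x$ in $\cX_0$ and
$T_i\to\infty$. By the theorem of Dani and Margulis and dominated convergence, the
double integral tends to $\int\varphi$ along this sequence. Compactness of $\cX_0$
completes the proof.
\end{proof}

\begin{lem}\label{mean}
If $f$ is even, then $\int_\cX\Theta=\nu\int f^2$.
\end{lem}

\begin{proof}
The function $\alpha$ is integrable, for instance by Theorem~\ref{moment} and
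Proposition~\ref{equi}. We have $\Phi(0)=\int f^2$ and $\int\Phi=2^d\int f^2$. If
$\xi\notin\Q^d$, integration over $\chi$ leaves $\Phi(0)$.

If $\xi\in\Q^d$, the function $c(x,y)=(-1)^{x\cdot y}\chi_0(x,y)$ is periodic. Its mean
$\bar c$ is $2^{-d}$ if $2\xi\in\Z^d$, and $0$ otherwise. The functional
$\Psi\mapsto\int_\cX\sum_{z\ne0}c(z)\Psi(gz)$ is a $G$-invariant measure on
$\R^{2d}\setminus\{0\}$, hence a multiple of Lebesgue measure. Test it on
$s^{2d}\Psi(s\,\cdot)$ and let $s\to0$, using \eqref{lip} for domination. This shows
that the multiple is $\bar c$. So $\int\Theta=\Phi(0)+\bar c\int\Phi$.
\end{proof}

\section{An elementary inequality}

\begin{lem}\label{elem}
Let $m,s_-,s_+\ge0$ be real numbers with $\tau=s_-+s_++1-2\ge0$. Put
$m_\pm=\min(m,2s_\pm)$ and $l=(m_-+m_+)/2$. There are $\pi_1,\pi_2,\pi_3\ge0$ with
sum $1$ and $\tau\pi_3\le l/4$ such that, for all real $i\in[0,l]$ and $n=2i-m_-$,
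\[
s_-\frac{m+n}2+s_+\frac{m-n}2-\frac{m^2-n^2}4-\frac12\ \le\
\tau\bigl(\pi_1i+\pi_2(l-i)+\pi_3|2i-l|\bigr).
\]
\end{lem}

\begin{proof}
Call the left side $g(i)$. It is a monic quadratic polynomial. We first show that
\begin{equation}\label{ends}
g(0)\le\tau l,\qquad g(l)\le\tau l,\qquad g(0)+g(l)\le\tau l+l^2/4 .
\end{equation}
Regard $g(l)-\tau l+\frac12$ as a continuous function of $m$. It equals
\[
\tfrac12(s_-+s_+)(m-m_-)-s_+m_++l-\tfrac14(m^2-m_+^2).
\]
This is at most $\frac12$, as we see in four cases.
\begin{itemize}
\item For $m\le2\min(s_-,s_+)$ it equals $(1-s_+)m\le\frac12$.
\item For $2s_+\le m\le2s_-$ it equals $(s_+-s_+^2)+(\frac m2-\frac{m^2}4)\le\frac12$.
\item For $2s_-\le m\le2s_+$ it is linear in $m$, and at $m=2s_+$ it equals
$(s_+-s_+^2)+(s_--s_-^2)\le\frac12$.
\item For $m\ge2\max(s_-,s_+)$ it is nonincreasing.
\end{itemize}
The bound for $g(0)$ follows by symmetry. Also,
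\[
g(0)+g(l)-\tau l=l-1+\sum_\pm(m-m_\pm)\Bigl(s_\pm-\frac{m+m_\pm}4\Bigr)
\le l-1\le\frac{l^2}4 .
\]
This proves \eqref{ends}.

If $g(0)+g(l)\le\tau l$, then by \eqref{ends} we can take $\pi_3=0$ with
$\tau l\pi_1\ge g(l)$ and $\tau l\pi_2\ge g(0)$. The claim follows by convexity.
Otherwise $\tau l>0$, and we take
\[
\pi_1=1-\frac{g(0)}{\tau l},\qquad\pi_2=1-\frac{g(l)}{\tau l},\qquad
\pi_3=\frac{g(0)+g(l)}{\tau l}-1 .
\]
These are nonnegative and $\tau\pi_3\le l/4$, by \eqref{ends}. The two sides of the
claimed inequality agree at $i=0$ and $i=l$. The right side minus the left side is
therefore $i(l-i)-2\tau\pi_3\min(i,l-i)$, which is nonnegative.
\end{proof}

\end{document}
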